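\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\size}{{\sf size}}
\newcommand{\varx}{{\bf x}}
\newcommand{\vary}{{\bf y}}
\newcommand{\bp}{{\bf p}}
\newcommand{\bq}{{\bf q}}
\newcommand{\bs}{{\bf s}}
\newcommand{\bv}{{\bf v}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bb}{{\bf b}}
\newcommand{\In}{{\sf In}}
\newcommand{\Out}{{\sf Out}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}

\title{Polynomial Lower Bounds for Inverses of Sparse Matrices}
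\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The circuit complexity of a {\em bilinear form} $\vary^TM\varx$ is, up to constants, the cost of applying the fixed matrix $M$ to a vector. We show that inverting $M$ can raise this cost by a polynomial factor. For an absolute constant $c>0$, there are $N\times N$ integer matrices $M$ with at most three non-zero entries in each row and column such that every arithmetic circuit over $\CC$ for $\vary^TM^{-1}\varx$ has size $\Omega(N^{1+c})$. The depth, the coefficients and the underlying graph of the circuit are unrestricted. The positions of the non-zero entries are explicit, and their values may be chosen at random.

Thus sparse linear systems cannot be solved with a near-linear number of arithmetic operations, even after unlimited preprocessing of the matrix, and feedback makes linear circuits polynomially smaller. We also obtain a nearly optimal bound for powering: for every $\eta>0$ there are matrices $W$ with circuits of size $O(n)$ such that $W^j$ needs size $j^{1-\eta}n$, for some $j=n^{\Omega(1)}$. The proofs apply the recent Euclidean pricing theorem to derivatives of polynomially large order.
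\end{abstract}

\section{Introduction}

An {\em arithmetic circuit} builds a polynomial from variables and field constants by additions and multiplications. We write $C(f)$ for the least number of fan-in two gates needed for $f$. Already in degree two this measure is poorly understood. For a {\em bilinear form} $\vary^TM\varx$ it agrees, up to constants, with the size of a smallest {\em linear circuit} for $\varx\mapsto M\varx$. Lower bounds here have been sought since the work of Valiant \cite{Val77} and of Nisan and Wigderson \cite{NW95}.

For a long time, progress required a restriction on the circuit. Ramya and Shastri \cite{RS25} restricted its graph to be {\em planar}. They proved an $\Omega(N\log N)$ bound for every totally regular $N\times N$ matrix, that is, every matrix whose square submatrices are all non-singular. Some such matrices have general circuits of linear size, so planarity has a cost. The separating matrices come from putting generic weights on an explicit graph.

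For {\em general circuits} the picture changed in November 2026, when Anthropic and OpenAI announced superpolynomial lower bounds for explicit polynomials of growing degree (see the account in \cite{Raz26}). One of the tools, due to OpenAI, is a theory of {\em Euclidean prices} for tensors. In degree two, OpenAI proved an $\Omega(N\sqrt{\log N})$ bound for Fourier transforms, which Alman showed to be tight (see \cite{Ye26}, and \cite{Tom26} for $\FF_2$). For matrices with indeterminate entries one can also count parameters, or differentiate the circuit once to obtain a tensor decomposition \cite[Appendix B]{Ye26} and then use the lower bound for matrix multiplication \cite{Ope26b}.

We study a basic structural question about this measure: can $M^{-1}$ be much harder than $M$? The arguments just mentioned do not tell the two apart. The inverse of a Fourier matrix is a Fourier matrix up to scaling. Inversion preserves the number of parameters. It also preserves the rank of the tensor of first derivatives, because $d(M^{-1})=-M^{-1}(dM)M^{-1}$. Indeed, the inverse of a sparse matrix has a linear-size circuit if cycles are allowed. A lower bound must therefore exploit the one restriction that general circuits still have, which is that their graph is {\em acyclic}.

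\subsection{Our results}

All circuits are over $\CC$, and $\size(M)$ denotes the least number of wires in a linear circuit for $M$. A statement holds for {\em generic} parameters if it holds outside a proper algebraic subset.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ with the following property. For every large $N$ one can construct, in time ${\rm poly}(N)$, a set $\Pi\subseteq[N]^2$ with at most three positions in each row and column, such that a generic matrix $M$ supported on $\Pi$ is invertible and satisfies
\[
\size(M^{-1})\geq N^{1+c}.
\]
The same holds with probability $1-o(1)$ if the entries on $\Pi$ are independent uniform integers from $[2^{N^3}]$.
\end{theorem}

The circuit is chosen after $M$, and its constants may depend on $M$ in any way. Hence the theorem applies to every method of solving $M\vary=\varx$ exactly by a circuit, however much work was spent on factoring or preconditioning $M$. It also shows that removing cycles from a linear circuit can cost a polynomial factor. To our knowledge, no unbounded gap was previously known for either inversion or cycle removal in linear circuits. For bilinear forms we get:

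\begin{corollary}\label{cor:bil}
For every large $N$ there is an invertible $M\in\CC^{N\times N}$ with $C(\vary^TM\varx)=O(N)$ and $C(\vary^TM^{-1}\varx)=\Omega(N^{1+c})$. The matrix can be taken sparse, or alternatively totally regular.
\end{corollary}

The same proof shows that there is in general almost no shortcut for applying one matrix many times in succession.

\begin{theorem}\label{thm:power}
For every $\eta>0$ there is an $\epsilon>0$ such that, for infinitely many $n$, some $W\in\CC^{n\times n}$ satisfies $\size(W)=O(n)$ and $\size(W^j)\geq j^{1-\eta}n$ for $j=\lceil n^\epsilon\rceil-1$.
\end{theorem}

Our constant $c$ is very small. The entries of our matrices are not explicit, so we do not improve the known bounds for explicit matrices.

\paragraph*{Outline of the proof.}
We use a matrix $W=TB$, where $T$ has $n$ free parameters and $B$ is much cheaper than $T$. We differentiate $(I-W)^{-1}T$ once in each of $k=n^\epsilon$ directions that change $T$, and in some directions that change $B$. For a suitable placement of its indices, the main term of the resulting tensor has the largest possible Euclidean price.

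In an acyclic circuit, the same derivative is a sum over sequences of wires that increase in time. If the circuit has far fewer than $kn$ wires, many consecutive derivatives of $T$ must fall in a short time window. Such a window depends on far fewer than $n$ parameters, and this lowers the price.

There are two obstacles. First, a wire weight is an arbitrary algebraic function of the parameters, so one wire can absorb any number of derivatives. We replace the weights by new ones that are defined implicitly by about $\sqrt n$ matrix--vector products, at the cost of an error of rank about $\sqrt n$. High derivatives of the new weights are built from low ones. As a result, every term has a defect located on a {\em bounded} number of indices. Second, the usual rule for the price of a sum loses too much when there are polynomially many indices. We prove a sum rule in which each defect pays only for its own indices (Lemma \ref{lem:local}).

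\paragraph*{Related work on inversion and feedback.}
Boppana and Lagarias \cite{BL87} studied the gap between the Boolean circuit complexities of a permutation and its inverse. Hiltgen \cite{Hil92} gave permutations for which the ratio approaches two. Constant-factor savings from cycles in Boolean circuits appear in \cite{Riv77,RB12}. On the algorithmic side, systems with $O(N)$ non-zero entries can be solved with $O(N^2)$ field operations \cite{Wie86}. For planar patterns, nested dissection \cite{LRT79} gives $\size(M^{-1})=O(N\log N)$ for generic $M$.

We use the pricing theorem as a black box. Differentiating along wires to first order appears in \cite{Ye26}, and lower bounds for families with few parameters are the theme of \cite{Raz10}. Other borrowed ideas are credited where they are used.

\section{Preliminaries}

Logarithms are to base two.

\begin{defn}[Networks and linear circuits]
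A {\em network} is a directed graph with weighted edges ({\em wires}) and with lists of input and output nodes. Let $A_{vu}$ be the weight of the wire $u\to v$. If $I-A$ is invertible, the network {\em computes} the submatrix of $(I-A)^{-1}$ with output rows and input columns. A {\em linear circuit} is an acyclic network. In that case each entry is a sum over paths of products of weights.
\end{defn}

\begin{defn}[Placed tensors]
Let a tensor have indices $i$ of dimensions $d_i$. For a set $S$ of indices put $V_S=\bigotimes_{i\in S}\CC^{d_i}$ and $\Lambda(S)=\sum_{i\in S}\log d_i$. Write $\Lambda$ for the sum over all indices. A {\em placement} gives each index a {\em site} $y_i$ in a Euclidean space. Sites may coincide. A {\em local map} is a linear map applied jointly to indices at one site. A {\em shared label} with $d$ values on a set of sites is the tensor $\sum_{a=1}^de_a\otimes\dots\otimes e_a$, with one index at each site.
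\end{defn}

\begin{defn}[Mean width]
For a finite set $Y$ of points, $\delta(Y)=\sqrt{2\pi}\,\mathbb{E}\max_{y\in Y}\langle g,y\rangle$, where $g$ is a standard Gaussian vector.
\end{defn}

The mean width of two points is their distance, and that of three points is half the perimeter of their triangle. It is monotone, and it is at most $\sqrt{4\pi\ln t}$ for $t$ points in the unit ball.

\subsection{A preliminary observation about bilinear forms}

\begin{lemma}\label{lem:bs}
For $M\in\CC^{N\times N}$ we have $C(\vary^TM\varx)=O(\size(M)+N)$ and $\size(M)=O(C(\vary^TM\varx)+N)$.
\end{lemma}

\begin{proof}
The first bound is immediate. For the second, compute the partial derivatives in $\vary$ by the theorem of Baur and Strassen \cite{BS83}. The $\varx$-linear part of any gate is a linear combination of those of its children, and keeping only these parts gives a linear circuit for $M\varx$.
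\end{proof}

\subsection{Some lemmas on Euclidean prices}

We use OpenAI's theorem in the form stated by Raz.

\begin{theorem}[Euclidean pricing; {\cite[Definition 4.6 and Theorem 2]{Raz26}}]\label{thm:price}
For each finite-dimensional Euclidean space there is a function $H$ on complex tensors placed in it, equal to $-\infty$ on zero tensors, finite on all others, and $0$ on non-zero tensors placed at one site, such that:
\begin{enumerate}
\item $H(\cT\otimes\cT')=H(\cT)+H(\cT')$.
\item Local maps do not increase $H$, and indices of dimension one do not affect it.
\item A shared label with $d$ values on $Y$ has price $\delta(Y)\log d$.
\item If $\cT_1,\dots,\cT_m$ have the same format and placement, with set of sites $Y$, then $H(\sum_j\cT_j)\leq\max_jH(\cT_j)+\delta(Y)\log m$.
\item For a fixed format and placement, every set $\{\cT:H(\cT)\leq b\}$ is Zariski closed.
\end{enumerate}
\end{theorem}

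By items 1--3, {\em moving} an index of dimension $d$ from $y$ to $y'$ raises the price by at most $\|y-y'\|\log d$: adjoin a label shared by $y$ and $y'$, and contract at $y$.

From now on, the indices of the tensors we study are placed at unit vectors. Preparing such a tensor at the origin and moving its indices shows that its price is at most $\Lambda$. The next lemma gives a case of equality. Its degeneration is modelled on the separation step, as we recall it, in OpenAI's upper bound for matrix multiplication \cite{Ope26a}.

\begin{lemma}\label{lem:twist}
Let $\sigma_1,\dots,\sigma_n$ be invertible $q\times q$ matrices and let $y,y'$ be unit vectors. Place the four indices of $\mathcal X=\sum_{u=1}^ne_u\otimes e_u\otimes\sigma_u$ at $y,-y,y',-y'$. Then $H(\mathcal X)\geq2\log n+2\log q$.
\end{lemma}

\begin{proof}
Fix $R>1$ and move the first two indices to $\pm Ry$, at cost $2(R-1)\log n$. Adjoin the tensor $\sum_{a+b+c=0}e_a\otimes e_b\otimes e_c$, where $a,b,c\in\mathbb Z_{3n}$, at the sites $Ry,-Ry,y'$. In the Fourier basis it is a shared label. Its price is therefore at most $(R+\sqrt{R^2+1})\log 3n\leq(2R+\frac1{2R})\log3n$. For $\tau\neq0$, apply the following maps at these three sites, where $\alpha,\beta,g$ range over $[n]$ and congruences are modulo $3n$:
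\begin{gather*}
e_u\otimes e_a\mapsto\sum_{\alpha-2u\equiv a}\tau^{u\alpha-u^2}e_u\otimes e_\alpha,\qquad
e_u\otimes e_b\mapsto\sum_{-\beta\equiv b}\tau^{-u\beta}e_u\otimes e_\beta,\\
e_c\otimes v\mapsto\sum_{2g\equiv c}\tau^{g^2}\sigma_g^{-1}v.
\end{gather*}
The surviving terms have $\alpha-\beta\equiv2(u-g)$. The two sides differ by less than $3n$, so they are equal, and the exponent of $\tau$ is $(u-g)^2$. As $\tau\to0$, only terms with $g=u$ and $\alpha=\beta$ remain. The limit is the product of a label with $n^2$ values on $\pm Ry$ and a label with $q$ values on $\pm y'$. By item 5,
\[
4R\log n+2\log q\leq H(\mathcal X)+2(R-1)\log n+\Big(2R+\frac1{2R}\Big)\log3n.
\]
The tensor $\mathcal X^{\otimes t}$ has the same form, with parameters $n^t$ and $q^t$. Apply the inequality to it and divide by $t$. Now let $t\to\infty$, and then $R\to\infty$.
\end{proof}

Let $S$ be a non-empty set of indices and let $U\subseteq V_S$ be spanned by $u_1,\dots,u_m$. Define $H(U)$ to be the price of $\sum_bu_b\otimes e_b$, with the new index at the origin. By item 2, this does not depend on the spanning list. Put
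\[
D(U)=\Lambda(S)-H(U),\qquad\delta(U)=\delta(\{0\}\cup\{y_i:i\in S\})\geq1.
\]
We call $D(U)$ the {\em deficiency} of $U$. Zero subspaces will be ignored.

\begin{lemma}[Local sum rule]\label{lem:local}
Let $U_\nu\subseteq V_{S_\nu}$ be finitely many subspaces, and write $D_\nu=D(U_\nu)$ and $\delta_\nu=\delta(U_\nu)$. If
\[
\sum_\nu\delta_\nu2^{-D_\nu/\delta_\nu}\leq\frac18,
\]
then every $\cT\in\sum_\nu U_\nu\otimes V_{\overline{S_\nu}}$ has $H(\cT)\leq\Lambda-1$.
\end{lemma}

\begin{proof}
Write $\cT=\sum_\nu\cT_\nu$ accordingly and expand $\cT^{\otimes t}$. A term corresponds to a partition $(Z_\nu)_\nu$ of $[t]$, where the copies in $Z_\nu$ use $\cT_\nu$. Fix the sizes $t_\nu=|Z_\nu|$, and let $\cT'$ be the sum of the terms with these sizes. For each $\nu$, take the following resources:
\begin{itemize}
\item $t_\nu$ copies of the tensor defining $H(U_\nu)$;
\item for each $i\notin S_\nu$, $t_\nu$ labels with $d_i$ values shared by $0$ and $y_i$;
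\item one label, whose value is a $t_\nu$-subset $Z_\nu$ of $[t]$, shared by $0$ and the sites of $S_\nu$.
\end{itemize}
These produce $\cT'$ by local maps. At $y_i$ there are $t$ copies of index $i$ in total, and the sets $Z_\nu$ with $i\in S_\nu$ are known. The site puts the copies that come from $U_\nu$ in the positions $Z_\nu$, and the other copies in the remaining positions, in a fixed order. If its sets overlap, it applies the zero map. The origin knows all the sets, and applies the zero map unless they partition $[t]$. For a partition, it knows every reordering. By a linear functional on its indices it can then produce any element of the corresponding tensor product of the spaces $U_\nu\otimes V_{\overline{S_\nu}}$, in particular the required term. Hence
\[
H(\cT')\leq\sum_\nu\left(t_\nu(\Lambda-D_\nu)+\delta_\nu\log\binom t{t_\nu}\right).
\]
Put $x_\nu=2^{-(D_\nu-2)/\delta_\nu}$, so that $\sum_\nu\delta_\nu x_\nu\leq1/2$. Since $\binom t{t_\nu}x_\nu^{t_\nu}\leq e^{tx_\nu}$, we get
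\[
H(\cT')\leq t(\Lambda-2)+t\log e\sum_\nu\delta_\nu x_\nu\leq t(\Lambda-1).
\]
There are polynomially many choices of sizes as $t$ grows. Item 4 gives $tH(\cT)\leq t(\Lambda-1)+O(\log t)$. Let $t\to\infty$.
\end{proof}

\section{A family of matrices and its derivatives}

Fix $0<\eta<1$. Choose an integer $\ell$ with $\ell\eta/2\geq3\sqrt{4\pi\ln(\ell+1)}$, and set
\[
h=50,\qquad\lambda=10^{-3},\qquad\beta=9h^2/\lambda^2,\qquad\kappa=(h+1)\beta\ell+h\beta.
\]
The constant $0<\epsilon\leq10^{-6}$ will be chosen small in terms of these. Let $r$ be a sufficiently large power of two, and put
\[
p=r^{25h},\qquad q=r^{24h},\qquad w=pq,\qquad n=p^2=wr^{50},\qquad k=\lceil n^\epsilon\rceil.
\]

\subsection{The matrices}

Our matrices act on $\CC^w=\CC^p\otimes\CC^q=(\CC^{r^{25}}\otimes\CC^{r^{24}})^{\otimes h}$.

Index a basis of $\CC^q$ by $\FF_2^{\log q}$. The Pauli matrices $\sigma_{a,b}:e_i\mapsto(-1)^{b\cdot i}e_{i+a}$ are invertible and form a basis of the $q\times q$ matrices. Tensoring them with the matrix units of order $p/q$ gives a basis $E_1,\dots,E_n$ of the $p\times p$ matrices. Let $\sigma_u$ be the Pauli factor of $E_u$. With parameters $z_1,\dots,z_n$, define
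\[
T=\sum_{u=1}^nz_u\,E_u\otimes\sigma_u.
\]
For $j\in[k-1]$ and $t\in[h]$, let $B_{j,t}$ be a matrix of independent parameters acting on $\CC^{r^{25}}\otimes\CC^{r^{24}}$. Define
\[
B_j=B_{j,1}\otimes\dots\otimes B_{j,h},\qquad B=B_1+\dots+B_{k-1},\qquad W=TB.
\]

\begin{lemma}\label{lem:upper}
$T$ and $B$ have linear circuits with $O(n)$ wires whose weights are affine functions of the parameters. Their graphs can be constructed in polynomial time.
\end{lemma}

\begin{proof}
The vector $\sum_i(-1)^{c\cdot i}e_i\otimes e_{i+t}$ is an eigenvector of $\sigma_{a,b}\otimes\sigma_{a,b}$, with eigenvalue $(-1)^{a\cdot c+b\cdot t}$. In this basis $T$ is block diagonal, with $q^2$ blocks of order $p/q$, and so has $n$ entries. The change of basis and its inverse are Walsh--Hadamard transforms composed with permutations. They need $O(w\log q)=O(n)$ wires.

Applying one factor $B_{j,t}$ takes $wr^{49}=n/r$ wires. There are fewer than $kh\leq r$ factors.
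\end{proof}

\subsection{The derivative tensor}

A {\em leg} stands for one differentiation. There are $k$ {\em heavy legs} $j\in[k]$, each of which ranges over $z_1,\dots,z_n$. There is one {\em light leg} $(j,t)$ for each $B_{j,t}$, which ranges over its entries. Let $\cL$ be the set of legs. For $S\subseteq\cL$, let $|S|$ be its number of legs and $g(S)$ its number of heavy legs.

A heavy leg has one tensor index, of dimension $n$. A light leg has four: its row and its column each consist of a {\em long} index of dimension $r^{25}$ and a {\em short} index of dimension $r^{24}$. We identify a set of legs with its set of indices when writing $V_S$ or $\Lambda(S)$. Note that $\Lambda(S)\leq|S|\log n$.

For a function $f$ of the parameters, let $f^{(S)}$ be the $V_S$-valued tensor of its mixed partial derivatives, with one derivative for each leg in $S$. The product rule reads
\[
(f_1f_2)^{(S)}=\sum_{S'\subseteq S}f_1^{(S')}\otimes f_2^{(S\setminus S')}.
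\]
For matrices we differentiate entrywise. The row and the column of a $w\times w$ matrix $\Psi$ each consist of $h$ long and $h$ short indices, and we count these among the indices of $\Psi^{(\cL)}$.

We group the long and short indices as follows. The set $\In_1$ is the column of $\Psi$, and $\Out_k$ is its row. For $j\in[k-1]$, the set $\Out_j$ consists of the column indices of the legs $(j,1),\dots,(j,h)$, and $\In_{j+1}$ consists of their row indices. Let $\cG_{i,j,l}$ be the tensor $\sum_ue_u\otimes(E_u\otimes\sigma_u)$ with $u$ on heavy leg $j$, columns on $\In_i$ and rows on $\Out_l$. Put
\[
\cH=\cG_{1,1,1}\otimes\dots\otimes\cG_{k,k,k}.
\]

\begin{lemma}\label{lem:taylor}
Let $\phi(x)=\sum_i\phi_ix^i$ be a power series and $\Psi=\phi(W)T$. At the origin of the parameter space, $\Psi^{(\cL)}=\phi_{k-1}\cH+\mathcal E$. Here $\mathcal E$ is a sum of tensors, each with a factor $\cG_{i,j,l}$ in which $i,j,l$ are not all equal.
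\end{lemma}

\begin{proof}
By comparing degrees, the only words that contribute are $TB_{\pi(k-1)}T\cdots B_{\pi(1)}T$ for permutations $\pi$, each with coefficient $\phi_{k-1}$. The heavy legs are assigned to the $k$ copies of $T$ in all possible ways. Each resulting term is a product of $k$ tensors $\cG_{i,j,l}$, one for each copy of $T$. The first has $i=1$, and each later one has $i$ equal to the previous $l$ plus one. So exactly one term has $i=j=l$ throughout, and it is $\cH$.
\end{proof}

\subsection{The placement}

For $b\in\{4,5\}$, let $\bs^b_j$ (with $j$ taken modulo $b$) be unit vectors with pairwise inner products $-1/(b-1)$. They sum to zero. The vectors $\bv^b_j=\frac1b\sum_{i=0}^{b-1}(\frac{b-1}2-i)\,\bs^b_{j-i}$ satisfy $\bv^b_j-\bv^b_{j-1}=\bs^b_j$ and $\|\bv^b_j\|^2=(b+1)/12$. Take the orthogonal sum of the two systems, scaled by $1/\sqrt2$. This gives unit vectors $\bs_j=\bv_j-\bv_{j-1}$ with
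\begin{equation}\label{eq:simplex}
\langle\bs_i,\bs_j\rangle\geq-\frac7{24},\qquad\Big\|\frac{\bv_{j-1}+\bv_j}2\Big\|^2=\frac5{24}\qquad\text{for all }i,j.
\end{equation}
Add new orthonormal directions $\ba_1,\bb_1,\dots,\ba_k,\bb_k$. Define $\mu>0$ by $\mu^2=(\frac{12}{25})^2-\frac{5+\lambda^2}{24}>0.022$, and set
\[
\bp_j=\sqrt{1-\lambda^2}\,\bs_j+\lambda\bb_j,\qquad
\bq_j=\frac{25}{12}\Big(\sqrt{1-\lambda^2}\,\frac{\bv_{j-1}+\bv_j}2+\mu\ba_j+\frac\lambda2\bb_j\Big).
\]
Both are unit vectors. Place heavy leg $j$ at $\bp_j$. Place the long indices of both $\In_j$ and $\Out_j$ at $-\bp_j$. Place the short indices of $\In_j$ at $\bq_j$, and those of $\Out_j$ at $-\bq_j$.

\begin{lemma}\label{lem:high}
$H(\cH)=\Lambda$.
\end{lemma}

\begin{proof}
The map $E_u\mapsto e_u$ is local at $-\bp_j$. It turns $\cG_{j,j,j}$ into the tensor of Lemma \ref{lem:twist}. Hence $H(\cH)\geq k(2\log n+2\log q)=\Lambda$.
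\end{proof}

Define the {\em force} of a set $S$ of indices by $F(S)=\sum_{i\in S}\frac{\log d_i}{\log n}\,y_i$. As $\log p=\frac12\log n$ and $\log q=\frac{12}{25}\log n$, we have
\[
F(\In_j)=\sqrt{1-\lambda^2}\,\bv_{j-1}+\mu\ba_j,\qquad
F(\Out_j)=-\sqrt{1-\lambda^2}\,\bv_j-\mu\ba_j-\lambda\bb_j.
\]
Heavy leg $j$ has force $\bp_j$, and light leg $(j,t)$ has force $\frac1h(\mu\ba_{j+1}-\mu\ba_j-\lambda\bb_j)$.

\begin{lemma}\label{lem:force}
Let $S\subseteq\cL$.
\begin{enumerate}
\item If $g(S)\in\{1,2\}$ and $|S|\geq2$, then $\|F(S)\|^2\geq1+10^{-5}$.
\item If $g(S)=2$, then $\|F(S)+\bp_j/2\|\geq1.03$ for every $j$.
\item If $\|F(S)\|<3$ and $g(S)\leq\beta\ell$, then $|S|<\kappa$. If moreover $g(S)=\beta\ell$, then $S$ contains $\ell$ consecutive heavy legs.
\end{enumerate}
Also, the set of indices of $\cG_{i,j,l}$ has force of norm at least $\lambda$ unless $i=j=l$.
\end{lemma}

\begin{proof}
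Let $\chi_j\in\{0,1\}$ record whether heavy leg $j$ is in $S$. Let $t_j$ be the fraction of the legs $(j,1),\dots,(j,h)$ that lie in $S$, with $t_0=t_k=0$. Then $F(S)$ is a sum of three orthogonal parts:
\[
F(S)=\sqrt{1-\lambda^2}\sum_j\chi_j\bs_j+\mu\sum_j(t_{j-1}-t_j)\ba_j+\lambda\sum_j(\chi_j-t_j)\bb_j.
\]
If $g(S)=2$, then \eqref{eq:simplex} gives $\|F(S)\|^2\geq(1-\lambda^2)\frac{17}{12}$. If $g(S)=1$ and $S$ has a light leg, then $t_{j-1}\neq t_j$ for at least two values of $j$. So $\|F(S)\|^2\geq1-\lambda^2+2\mu^2/h^2\geq1+10^{-5}$. This proves item 1. For item 2, the squared norm is at least $(1-\lambda^2)(\frac94-4\cdot\frac7{24})>1.08$.

For item 3, call $j\in[k]$ a {\em break} if $t_{j-1}\neq t_j$ or $\chi_j\neq t_j$. Each break adds at least $\lambda^2/h^2$ to $\|F(S)\|^2$, so there are fewer than $\beta$ breaks. If $t_j\neq0$, then $\chi_j=1$ or $j$ is a break. Hence $|S|<(h+1)g(S)+h\beta\leq\kappa$. If a maximal run of consecutive heavy legs of $S$ ends at $j$, then $j$ or $j+1$ is a break, and different runs give different breaks. So there are fewer than $\beta$ runs. When $g(S)=\beta\ell$, one of them has length at least $\ell$.

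Finally, the force of $\cG_{i,j,l}$ has the component $\mu(\ba_i-\ba_l)+\lambda(\bb_j-\bb_l)$.
\end{proof}

\subsection{Defects}

\begin{defn}[Defect systems]
A {\em defect system} over a field $\FF\supseteq\CC$ consists of the following subspaces, with scalars extended to $\FF$.
\begin{enumerate}
\item[(a)] For each $S\subseteq\cL$ with $|S|\leq2\kappa$ and $\|F(S)\|^2\geq1+10^{-5}$, a subspace of $V_S$ of dimension at most $n^{1+2\epsilon}$.
\item[(b)] For each $S\subseteq\cL$ with $|S|\leq2\kappa$ and $\|F(S)\|\geq3$, a subspace of $V_S$ of dimension at most $n^{5/2}$.
\item[(c)] For each $S\subseteq\cL$ with $|S|\leq\kappa$ and $g(S)=2$, and each heavy leg $j\notin S$, a subspace spanned by tensors $x_e\otimes x'_{e,i}$. Here $x_e\in V_{\{j\}}$, $x'_{e,i}\in V_S$, $1\leq e\leq n^{1+2\epsilon}$ and $1\leq i\leq n^{1/2+\epsilon}$.
\item[(d)] For each set $S$ of $\ell$ consecutive heavy legs, $k$ subspaces of the form $\bigotimes_{j\in S}U_j$, where $U_j\subseteq V_{\{j\}}$ has dimension at most $nk^{-\eta/2}$.
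\item[(e)] The lines spanned by the tensors $\cG_{i,j,l}$ with $i,j,l$ not all equal.
\end{enumerate}
Let $\cN(\FF)$ be the set of tensors that lie in $\sum_\nu U_\nu\otimes V_{\overline{S_\nu}}$ for some defect system $(U_\nu\subseteq V_{S_\nu})_\nu$. Let $\overline\cN$ be the Zariski closure of $\cN(\CC)$.
\end{defn}

\begin{lemma}\label{lem:low}
If $\epsilon$ is small enough in terms of $\eta$, and $r$ is large, then $\cH\notin\overline\cN$.
\end{lemma}

\begin{proof}
We check that every defect system over $\CC$ satisfies the hypothesis of Lemma \ref{lem:local}. Then $H\leq\Lambda-1$ on $\cN(\CC)$, and so on $\overline\cN$ by item 5 of Theorem \ref{thm:price}. Lemma \ref{lem:high} then finishes the proof.

For a unit vector $y$ we have $\|y-u\|\leq1-\langle y,u\rangle+\|u\|^2/2$. So moving the indices of $S$ from a point $u$ to their sites costs at most
\begin{equation}\label{eq:move}
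\Lambda(S)\big(1+\|u\|^2/2\big)-\langle F(S),u\rangle\log n.
\end{equation}
This use of an auxiliary site follows \cite[Lemma 5.2]{Raz26}, where it is credited to OpenAI.

{\em Kinds (a), (b) and (e).} Put $\gamma=10^{-6}$. In each case $\dim U\leq n^{\|F(S)\|-\gamma}$ and $\Lambda(S)\leq2\kappa\log n$. Let $u$ have the direction of $F(S)$ and length $\gamma/(2\kappa)$. Prepare the tensor defining $H(U)$ at $u$, and move its extra index to the origin, at cost $\|u\|\log\dim U$. By \eqref{eq:move}, $D(U)\geq\frac{\gamma^2}{4\kappa}\log n$.

{\em Kind (c).} Let $u$ have the direction of $F(S)+\bp_j/2$ and length $\rho=1/(100\kappa)$. Share the label $e$ on $\{0,u,\bp_j\}$ and the label $i$ on $\{0,u\}$. Prepare $x_e$ at $\bp_j$ and $x'_{e,i}$ at $u$, and move the indices of $S$ to their sites. The triangle has mean width
\[
\tfrac12\big(1+\rho+\|\bp_j-u\|\big)\leq1+\tfrac\rho2-\tfrac12\langle\bp_j,u\rangle+\tfrac{\rho^2}4.
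\]
The label $i$ costs at most $\rho(\frac12+\epsilon)\log n$. By \eqref{eq:move} and item 2 of Lemma \ref{lem:force},
\[
\frac{D(U)}{\log n}\geq\rho\big(\|F(S)+\bp_j/2\|-1\big)-\kappa\rho^2-5\epsilon\geq\frac{2\cdot10^{-4}}\kappa-5\epsilon.
\]

For these four kinds and small $\epsilon$, we thus have $\delta(U)=O(1)$ and $D(U)=\Omega(\log n)$, with constants independent of $\epsilon$. There are $O(k^{2\kappa})=O(n^{2\kappa\epsilon})$ such subspaces. If $\epsilon$ is small enough, they contribute $o(1)$ to the sum in Lemma \ref{lem:local}.

{\em Kind (d).} Each $U_j$ needs only a label with $\dim U_j$ values on $\{0,\bp_j\}$. So $D(U)\geq\frac{\ell\eta}2\log k$. Also $\delta(U)\leq\sqrt{4\pi\ln(\ell+1)}$. By the choice of $\ell$, each subspace contributes $O(k^{-3})$. There are at most $k^2$ of them, so they too contribute $o(1)$.
\end{proof}

\section{Lower bounds for linear circuits}

All our results follow from the next theorem, in which $\epsilon$ is as in Lemma \ref{lem:low} and $r$ is large.

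\begin{theorem}\label{thm:tech}
Let $\zeta=(\zeta_1,\dots,\zeta_d)$ consist of the parameters of $T$ and $B$, and possibly others. Consider a network, possibly with cycles, whose weights are affine functions of $\zeta$ and for which $I-A$ is invertible at $\zeta=0$. Suppose that $d$ and the numbers of nodes and wires are at most $kn\log n$. Suppose that the $w\times w$ matrix $\Psi(\zeta)$ it computes equals $\phi(W)T$ when the other parameters vanish, where $\phi_{k-1}\neq0$. Then $\size(\Psi(\zeta))>k^{1-\eta}n$ for generic $\zeta$.
\end{theorem}

Fix an acyclic graph with $s\leq k^{1-\eta}n$ wires, and let $\Gamma(c)$ be the matrix it computes with weights $c=(c_1,\dots,c_s)$. We may assume it has at most $2s+2w$ nodes, so there are finitely many such graphs. Let $\KK$ be the algebraic closure of $\CC(\zeta)$. By the Nullstellensatz, it suffices to show that $\Gamma(c)=\Psi$ has no solution in $\KK^s$. Assume that it has one, and put
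\[
\Delta(c)=\Psi-\Gamma(c),\qquad m=\lfloor\sqrt{d+s}\rfloor+1.
\]

\subsection{Replacing the weights}

The next lemma combines two known ideas. Testing a matrix from a family on a number of vectors that is the square root of the description length is familiar from matrix learning \cite{AAC25}. Perturbing a singular system to make it regular is the device of B\"urgisser's factor theorem \cite{Bur04}.

\begin{lemma}\label{lem:weights}
There are a matrix $X\in\CC^{w\times m}$, polynomials $f_1,\dots,f_s$ in $c$, and a point $c^*\in\KK[[\tau]]^s$ such that:
\begin{enumerate}
\item each $f_i$ is a complex linear combination of $1$, the $c_e$, and the entries of $\Delta(c)X$;
\item $f_i(c^*)\in\CC[\tau]$ for all $i$, and the Jacobian $(\partial f_i/\partial c_e)$ at $c^*$ is invertible over $\KK((\tau))$;
\item $\Delta(c^*)$ has rank less than $m$ modulo $\tau$.
\end{enumerate}
\end{lemma}

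\begin{proof}
Consider the complex triples $(\zeta,c,X)$ for which $\Delta$ is defined, has rank at least $m$, and satisfies $\Delta X=0$. They form a set of dimension at most $d+s+m(w-m)<mw$. So we can fix an $X$ that occurs in no such triple. For this $X$, the equation $\Delta X=0$ implies that $\Delta$ has rank less than $m$. By the Nullstellensatz, the implication also holds over $\KK$.

The set $\{c\in\KK^s:\Delta(c)X=0\}$ is non-empty by assumption. Cut it with general affine hyperplanes to obtain a non-empty finite set $Z$. The hyperplanes can have complex coefficients, since $\CC$ is Zariski dense in $\KK$. Now choose $f_1,\dots,f_s$ in turn from the complex span of the equations defining $Z$. Choose $f_i$ so that it does not vanish on any positive-dimensional component of $\{f_1=\dots=f_{i-1}=0\}$. This excludes only finitely many proper subspaces of the span. The map $f=(f_1,\dots,f_s)$ then has a finite zero set containing $Z$. Pick $c^0\in Z$.

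In characteristic zero, the critical values of $f:\KK^s\to\KK^s$ lie in a hypersurface $\{P=0\}$. Pick $b\in\CC^s$ with $P(b)\neq0$. An irreducible component of $\{(c,t):f(c)=tb\}$ through $(c^0,0)$ has dimension at least one, and it meets $t=0$ in a finite set. So it is a curve on which $t$ is not constant. A branch of this curve gives $c^*\in\KK[[\tau]]^s$ with $c^*\equiv c^0\pmod\tau$ and $f(c^*)=\tau^jb$ for some $j\geq1$. Since $P(\tau^jb)\neq0$, the point $c^*$ is not critical. Item 3 holds because $\Delta(c^0)X=0$.
\end{proof}

From now on we work over $\FF=\KK((\tau))$, give the circuit the weights $c^*$, and write $\Gamma,\Delta$ for $\Gamma(c^*),\Delta(c^*)$. The partial derivatives in $\zeta$ extend uniquely to commuting derivations of $\KK$, and then coefficientwise to $\FF$. So $f^{(S)}$ is defined for all $f\in\FF$.

Let $\mathcal I,\mathcal J$ be the rows and columns of a largest submatrix of $\Delta$ that is non-singular modulo $\tau$. Both sets have fewer than $m$ elements. Define
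\begin{equation}\label{eq:skeleton}
Q=(\Delta_{\mathcal I,\mathcal J})^{-1},\qquad\widetilde\Psi=\Gamma+\Delta_{*,\mathcal J}\,Q\,\Delta_{\mathcal I,*},
\end{equation}
where the second summand is zero if $\mathcal I$ is empty. The entries of $\widetilde\Psi$ lie in $\KK[[\tau]]$, and $\widetilde\Psi\equiv\Psi\pmod\tau$.

Put the network for $\Psi$ and the circuit side by side. Let $A$ be their joint weight matrix, let $\omega_e$ be the weight of wire $e$, and put $G=(I-A)^{-1}$. Then $\Delta=P_{\rm out}GP_{\rm in}$ for constant matrices $P_{\rm out},P_{\rm in}$. Let $X'$ be $X$ with the unit columns indexed by $\mathcal J$ appended, and let $Y$ consist of the unit rows indexed by $\mathcal I$.

A {\em signal} is an entry of $GP_{\rm in}X'$ or of $YP_{\rm out}G$. The signals {\em of a wire} $u\to v$ are those in row $u$ of the first matrix and in column $v$ of the second. There are at most $3m$ of them. The entries of $\Delta X$, $\Delta_{*,\mathcal J}$ and $\Delta_{\mathcal I,*}$ are complex linear combinations of signals.

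\begin{lemma}\label{lem:rec}
Let $|S|\geq2$, and let $f$ be a weight or a signal. Then $f^{(S)}$ lies in the $\FF$-span $\mathcal P_S$ of the tensors $\omega_e^{(S_1)}\otimes\alpha^{(S_2)}$, where $\alpha$ is a signal of the wire $e$ and $S=S_1\sqcup S_2$ with both parts non-empty.
\end{lemma}

\begin{proof}
Differentiating $(I-A)G=G(I-A)=I$ gives
\begin{equation}\label{eq:res}
G^{(S)}=\sum_{\emptyset\neq S_1\subseteq S}GA^{(S_1)}G^{(S\setminus S_1)}=\sum_{\emptyset\neq S_1\subseteq S}G^{(S\setminus S_1)}A^{(S_1)}G.
\end{equation}
Multiply the first expression by $P_{\rm in}X'$ on the right, or the second by $YP_{\rm out}$ on the left. All terms with $S_1\neq S$ then have entries in $\mathcal P_S$. The weights of the network for $\Psi$ are affine, so only the weights $c^*_e$ contribute to $A^{(S)}$. Thus every signal $\alpha$ satisfies
\[
\alpha^{(S)}\equiv\sum_{e=1}^s\frac{\partial\alpha}{\partial c_e}\,(c^*_e)^{(S)}\pmod{\mathcal P_S}.
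\]
By item 1 of Lemma \ref{lem:weights}, the same congruence holds with $f_i(c^*)$ in place of $\alpha$. By item 2, its left side is then zero and its coefficient matrix is invertible. So every $(c^*_e)^{(S)}$ lies in $\mathcal P_S$, and hence so does every $\alpha^{(S)}$.
\end{proof}

\subsection{Every term has a defect}

Order the $s$ wires of the circuit so that they increase along every path. Cut this order into at most $2k^{1-\eta/2}$ consecutive {\em windows}, each with at most $nk^{-\eta/2}$ wires. Let $A_t$ be the part of $A$ formed by window $t$. For an ordered partition $(S_1,\dots,S_b)$ of $S$ into non-empty parts, call
\[
A_t^{(S_b)}GA_t^{(S_{b-1})}G\cdots GA_t^{(S_1)}
\]
a {\em stretch} on $S$. Its number of non-zero entries is at most the square of the size of window $t$. So for $|S|\leq2\kappa$, all stretches on $S$ together have $O(s^2)$ non-zero entries.

We define a defect system over $\FF$ by giving spanning sets for its subspaces.
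\begin{enumerate}
\item[(a)] Take $f^{(S)}$ for all weights $f$ and all entries $f$ of $\Delta_{\mathcal I,\mathcal J}$ and $Q$.
\item[(b)] Take $f^{(S)}$ for all weights, signals and entries of $Q$. Add the entries of all stretches on $S$.
\item[(c)] Take $\omega_e^{(\{j\})}\otimes\alpha^{(S)}$ for all wires $e$ and all signals $\alpha$ of $e$.
\item[(d)] For each window take one subspace, with $U_j$ spanned by the $\omega_e^{(\{j\})}$ for $e$ in that window.
\end{enumerate}
The numbers of nodes and wires, and also $m^2$, are $O(n^{1+\epsilon}\log n)$. There are at most $k$ windows. So all the size limits in the definition hold for large $n$.

Call a tensor on a set $S$ of legs {\em negligible} if it is a sum of tensors, each with a factor from one of these subspaces. A tensor product with a negligible factor is negligible. Say that $S$ is {\em live} for $f$ if $f^{(S)}$ is not negligible.

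\begin{claim}\label{cl:one}
If $S$ is live for a signal, then $g(S)\leq2$ and $|S|<\kappa$. If $S$ is live for a weight, then either $S$ is a single heavy leg, or $g(S)=0$ and $|S|<\kappa$.
\end{claim}

\begin{proof}
We use induction on $|S|$. The case $|S|\leq1$ is clear. Otherwise, by Lemma \ref{lem:rec}, some $\omega_e^{(S_1)}\otimes\alpha^{(S_2)}$ is not negligible, where $\alpha$ is a signal of $e$. Then $S_1$ and $S_2$ are both live, so $|S|<2\kappa$ and $g(S)\leq3$.

If $g(S)=3$, then $S_1$ is a single heavy leg and $g(S_2)=2$. The product is then negligible by (c). Hence $g(S)\leq2$. If $|S|\geq\kappa$, item 3 of Lemma \ref{lem:force} gives $\|F(S)\|\geq3$, and $S$ is not live by (b). Finally, for a weight, item 1 of that lemma and (a) exclude $g(S)\in\{1,2\}$.
\end{proof}

\begin{claim}\label{cl:two}
All entries of $(\Delta_{*,\mathcal J}\,Q\,\Delta_{\mathcal I,*})^{(\cL)}$ are negligible.
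\end{claim}

\begin{proof}
By Claim \ref{cl:one} and (a), every set that is live for an entry of $\Delta_{\mathcal I,\mathcal J}$ has $g(S)\leq1$ and $|S|<\kappa$. We show the same for $Q$ by induction. For non-empty $S$,
\[
Q^{(S)}=-\sum_{\emptyset\neq S_1\subseteq S}Q\,\Delta_{\mathcal I,\mathcal J}^{(S_1)}\,Q^{(S\setminus S_1)}.
\]
So a live set has $g(S)\leq2$ and $|S|<2\kappa$. Then (a) excludes $g(S)=2$, and (b) excludes $|S|\geq\kappa$.

By the product rule, a live set for an entry of the triple product has at most $2+1+2$ heavy legs. But $g(\cL)=k>5$.
\end{proof}

The next claim is where the order of the wires matters.

\begin{claim}\label{cl:three}
All entries of $\Gamma^{(\cL)}$ are negligible.
\end{claim}

\begin{proof}
Iterate \eqref{eq:res} on the circuit and split its weight matrix into windows. This writes $\Gamma^{(\cL)}$ as a sum of submatrices of the products
\[
GA_{t_b}^{(S_b)}G\cdots GA_{t_1}^{(S_1)}G,
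\]
over ordered partitions $(S_1,\dots,S_b)$ of $\cL$ and windows $t_1,\dots,t_b$. The circuit is acyclic, so such a product vanishes unless $t_1\leq\dots\leq t_b$.

Suppose that some product has a non-negligible entry. Then every $S_i$ is live for a weight, and Claim \ref{cl:one} applies to it. Some window $t$ receives at least $k^{\eta/2}/2\geq\beta\ell$ heavy legs, and the factors with $t_i=t$ are consecutive. Starting from the first of them, take factors until the union $S$ of their sets has $\beta\ell$ heavy legs or at least $\kappa$ legs. These factors form a stretch on $S$, with $g(S)\leq\beta\ell$ and $|S|<2\kappa$.

If $\|F(S)\|\geq3$, the entries of this stretch are negligible by (b). Otherwise item 3 of Lemma \ref{lem:force} gives $|S|<\kappa$. Then $g(S)=\beta\ell$, so $S$ contains $\ell$ consecutive heavy legs. Each of them is a part $S_i$ by itself, with $t_i=t$. The entries of the stretch are then negligible by (d). In both cases the whole product is negligible, a contradiction.
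\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tech}]
By \eqref{eq:skeleton} and Claims \ref{cl:two} and \ref{cl:three}, we have $\widetilde\Psi^{(\cL)}\in\cN(\FF)$. Over every field, $\cN$ is the image of one polynomial map with integer coefficients, whose arguments are the spanning vectors and their cofactors. So every complex polynomial that vanishes on $\cN(\CC)$ vanishes at $\widetilde\Psi^{(\cL)}$.

Reduction modulo $\tau$ commutes with the derivations, so these polynomials vanish at $\Psi^{(\cL)}$. The entries of this tensor are rational functions of $\zeta$ that are defined at $0$. By Lemma \ref{lem:taylor}, evaluating there gives $\phi_{k-1}\cH+\mathcal E\in\overline\cN$.

The set $\cN(\CC)$ is invariant under scaling and, because of kind (e), under adding multiples of $\mathcal E$. The same is true of its closure. Hence $\cH\in\overline\cN$, contradicting Lemma \ref{lem:low}.
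\end{proof}

\section{Lower bounds for inverses and powers}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\eta=1/2$. Start from the circuit for $T$ in Lemma \ref{lem:upper}, and feed its outputs back to its inputs through the circuit for $B$. Every cycle passes through $T$ by a wire whose weight vanishes at the origin, so $I-A$ is invertible there. The network computes $\sum_i(TB)^iT=(I-W)^{-1}T$.

Replace large fan-in and fan-out by binary trees of new nodes. The network now has $O(n)$ nodes, and all in-degrees and out-degrees are at most two. Consecutive admissible values of $n$ differ by a constant factor. So, given a large $N$, we can choose $n=\Theta(N)$ and add isolated nodes to get exactly $N$ nodes.

Let $\Pi$ consist of the diagonal and the positions of the wires. Add a new parameter to the weight at each position of $\Pi$, using loops for the diagonal. Then $M=I-A$ is an affine function of $O(n)$ parameters, and it ranges over all matrices supported on $\Pi$. Theorem \ref{thm:tech} applies with $\phi(x)=1/(1-x)$. For generic $M$, a submatrix of $M^{-1}$ therefore needs more than $n^{1+\epsilon/2}$ wires. This proves the first statement with $c=\epsilon/3$.

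For the second, fix an acyclic graph with fewer than $N^{1+c}$ wires. Consider the variety of triples consisting of $M$, a matrix $M'$ with $MM'=I$, and weights with which the graph computes $M'$. It is defined by $2N^2$ equations of degree at most $N^2$. Its projection to $M$ is not dense, by the first statement. By the B\'ezout inequality \cite{Hei83}, the projection lies in a hypersurface of degree $2^{O(N^2\log N)}$. There are $2^{O(N^2\log N)}$ graphs. So all exceptional matrices, including the singular ones, are zeros of one non-zero polynomial of degree $2^{O(N^2\log N)}$. The Schwartz--Zippel lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bil}]
The sparse case follows from Theorem \ref{thm:main} and Lemma \ref{lem:bs}.

Weighted superconcentrators give a totally regular $N\times N$ matrix $R$ with $\size(R)=O(N)$ (\cite{Val77}; see also \cite{RS25}). To the network above, add a circuit for $-tR$ that leads from its $N$ nodes back to the same nodes, where $t$ is one more parameter. The new network computes a submatrix of $(M+tR)^{-1}$, and Theorem \ref{thm:tech} applies to it. Every minor of $M+tR$ is a polynomial in $t$ with non-zero leading coefficient. So for generic $M$ and $t$, the matrix $M+tR$ is totally regular and has both stated properties.
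\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:power}]
We may assume $\eta<1$. Apply Theorem \ref{thm:tech}, with $\eta/2$ in place of $\eta$, to the circuit with $O(kn)$ wires for $W^{k-1}T$. For generic parameters,
\[
\size(W^{k-1})\geq k^{1-\eta/2}n-O(n)\geq k^{1-\eta}n.
\]
Pad $W$ with zeros to order $n$.
\end{proof}

\section{Discussion and Open Problems}

\begin{enumerate}
\item What is the best exponent in Theorem \ref{thm:main}? Our value is small because we count all defects on up to $2\kappa$ legs, and $\kappa$ is a very large constant.
\item Can the entries be made explicit? This would give an $N^{1+c}$ lower bound for an explicit bilinear form. Our argument differentiates with respect to the entries, so it says nothing about any one given matrix.
\item Does a polynomial gap hold over $\FF_2$, or for Boolean circuits? The pricing theorem holds over every field, but our use of generic points and derivations does not extend to a fixed finite field.
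\item By nested dissection, the pattern in Theorem \ref{thm:main} cannot be planar. Is there a planar pattern whose generic inverse needs circuits of superlinear size?
\end{enumerate}

\begin{thebibliography}{Ope26b}

\bibitem[AAC25]{AAC25} N. Amsel et al. Query efficient structured matrix learning. Preprint, 2025.

\bibitem[BS83]{BS83} W. Baur and V. Strassen. The complexity of partial derivatives. {\em Theoretical Computer Science} 22, 1983.

\bibitem[BL87]{BL87} R. Boppana and J. Lagarias. One-way functions and circuit complexity. {\em Information and Computation} 74, 1987.

\bibitem[B\"ur04]{Bur04} P. B\"urgisser. The complexity of factors of multivariate polynomials. {\em Foundations of Computational Mathematics} 4, 2004.

\bibitem[Hei83]{Hei83} J. Heintz. Definability and fast quantifier elimination in algebraically closed fields. {\em Theoretical Computer Science} 24, 1983.

\bibitem[Hil92]{Hil92} A. Hiltgen. Constructions of feebly-one-way families of permutations. In {\em AUSCRYPT}, 1992.

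\bibitem[LRT79]{LRT79} R. Lipton, D. Rose and R. Tarjan. Generalized nested dissection. {\em SIAM Journal on Numerical Analysis} 16, 1979.

\bibitem[NW95]{NW95} N. Nisan and A. Wigderson. On the complexity of bilinear forms. In {\em STOC}, 1995.

\bibitem[Ope26a]{Ope26a} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, October 2026.

\bibitem[Ope26b]{Ope26b} OpenAI. The matrix multiplication exponent is nine fourths. Preprint, November 2026.

\bibitem[RS25]{RS25} C. Ramya and P. Shastri. Lower bounds for planar arithmetic circuits. In {\em ITCS}, 2024. Full version arXiv:2509.11322, 2025.

\bibitem[Raz10]{Raz10} R. Raz. Elusive functions and lower bounds for arithmetic circuits. {\em Theory of Computing} 6, 2010.

\bibitem[Raz26]{Raz26} R. Raz. Exponential lower bounds for non-commutative circuits. arXiv:2612.06725, 2026.

\bibitem[RB12]{RB12} M. Riedel and J. Bruck. Cyclic Boolean circuits. {\em Discrete Applied Mathematics} 160, 2012.

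\bibitem[Riv77]{Riv77} R. Rivest. The necessity of feedback in minimal monotone combinational circuits. {\em IEEE Transactions on Computers} 26, 1977.

\bibitem[Tom26]{Tom26} T. S. Tomar. Lower bounds for inner product and Kronecker powers: composite moduli, threshold gates, and linear circuits of every depth. arXiv:2612.00720, 2026.

\bibitem[Val77]{Val77} L. Valiant. Graph-theoretic arguments in low-level complexity. In {\em MFCS}, 1977.

\bibitem[Wie86]{Wie86} D. Wiedemann. Solving sparse linear equations over finite fields. {\em IEEE Transactions on Information Theory} 32, 1986.

\bibitem[Ye26]{Ye26} L. Ye. Depth--size tradeoffs for the Walsh--Hadamard transform. arXiv:2612.27217, 2026.

\end{thebibliography}

\end{document}
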